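\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Xc}{X_{\textnormal{can}}}
\newcommand{\sR}{\textnormal{R}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
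\numberwithin{equation}{section}

\begin{document}

\title[Ricci curvature estimates at singular fibres]{Ricci curvature estimates at singular fibres for long-time solutions of the K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold with semi-ample canonical bundle and intermediate Kodaira dimension. The normalized K\"ahler-Ricci flow collapses $X$ to its canonical model, and its Ricci curvature is known to stay bounded away from the singular fibres. We prove that it also stays bounded on a full neighborhood of every fibre with canonical singularities. The dimension, the Kodaira dimension and the initial metric are arbitrary, and the singularities need not be isolated or conical. The proof rests on a Schauder estimate for the complex Hessian which is uniform under both the collapse of the fibres and the formation of bubbles at their singular points.
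\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n$ with semi-ample canonical bundle. For every K\"ahler metric $g_0$, the normalized K\"ahler-Ricci flow
\begin{equation}\label{krflow}
\frac{\partial g}{\partial t}=-\ric(g)-g,\qquad g|_{t=0}=g_0,
\end{equation}
exists for all $t\geq 0$. Write $\Phi:X\to\Xc$ for the pluricanonical map and $X_y$ for its fibres. We consider the collapsing case $0<\kappa<n$, where $\kappa=\dim\Xc$ is the Kodaira dimension.

Song and Tian \cite{ST1,ST2} identified the weak limit of the flow with a twisted K\"ahler-Einstein metric on $\Xc$, and they bounded the scalar curvature on all of $X$ \cite{ST3}. Jian and Song \cite{JS} bounded the diameter, and Lee, Tosatti and Zhang \cite{LTZ} proved Gromov-Hausdorff convergence to the canonical model. The full curvature tensor is usually unbounded, even near a smooth fibre \cite{TZ}. The Ricci curvature is bounded on compact sets that avoid the singular fibres. This was shown by Fong and Lee \cite{FL} for isotrivial fibrations, by Jian and Song \cite{JS} for $\kappa=1$, and by Hein, Lee and Tosatti \cite{HLT} in general; see \cite{Kon} for derivative estimates.

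These arguments use the bounded geometry of the rescaled smooth fibres. At a singular point of a fibre, the rescaled metrics themselves degenerate, and the curvature can concentrate at a whole sequence of smaller scales. Our main theorem says that the Ricci curvature nevertheless remains bounded.

We call $X_y$ a \emph{canonical fibre} if $y$ is a smooth point of $\Xc$ and the scheme-theoretic fibre is a normal variety of dimension $n-\kappa$ with canonical singularities.

\begin{theorem}\label{main1}
Let $g(t)$ solve (\ref{krflow}) with an arbitrary initial K\"ahler metric, and let $X_{y_0}$ be a canonical fibre. There are a neighborhood $U$ of $y_0$ and a constant $C$ such that
$$\sup_{\Phi^{-1}(U)}|\ric(g(t))|_{g(t)}\leq C\qquad\text{for all } t\geq 0.$$
\end{theorem}

\begin{corollary}\label{maincor}
If all fibres of $\Phi$ are canonical, then every solution of (\ref{krflow}) has uniformly bounded Ricci curvature on $X\times[0,\infty)$.
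\end{corollary}

For example, the corollary applies to a general hypersurface of bidegree $(k,N+1)$ in $\mathbb P^\kappa\times\mathbb P^N$ with $k\geq\kappa+2$, as long as $\kappa$ is smaller than the codimension of the non-canonical locus among forms of degree $N+1$. For smooth fibres, our argument gives a proof of the Ricci bound of \cite{HLT} that uses no asymptotic expansion.

The scales below the size of the fibres are handled by a local elliptic estimate.

\begin{definition}
A pointed K\"ahler manifold $(M,\omega,x)$ of dimension $n\geq2$ is \emph{$A$-admissible} if the following hold.
\begin{enumerate}
\item $M$ is Stein, $\omega$ has a global potential, and there is a holomorphic $n$-form $\Omega$ with $A^{-1}\leq|\Omega|_\omega\leq A$.
\item $B(x,1)\Subset M$, $|\ric|\leq1$ on $B(x,1)$, and $\vol B(x,1)\geq A^{-1}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main2}
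If $(M,\omega,x)$ is $A$-admissible and $0<\alpha<1$, then every smooth real function $v$ satisfies
\begin{equation}\label{schauder}
|\ddbar v|(x)\leq C(n,A,\alpha)\left(\|v\|_{L^\infty(B(x,1))}+\|\Delta v\|_{C^\alpha(B(x,1))}\right).
\end{equation}
\end{theorem}

On a Calabi-Yau cone, harmonic functions of subquadratic growth are pluriharmonic; see Hein-Sun \cite{HS} and Chiu \cite{Ch}. Iterating this fact, in the spirit of Chiu-Sz\'ekelyhidi \cite{CS}, loses a factor $1+o(1)$ at each almost conical scale. The difficulty is to show that these losses are summable. We measure them with a monotonicity formula, and sum them with a \L ojasiewicz-type inequality for the volume ratio. For cones with smooth link, inequalities of this kind are due to Colding and Minicozzi \cite{CM}. Our cones have arbitrary singular sets. We work instead with the holomorphic functions of Donaldson and Sun \cite{DS1,DS2}, and compare the volume ratio with a Bott residue \cite{Bo}. This last step is a quantitative form of the volume minimization of Martelli, Sparks and Yau \cite{MSY}.

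We do not treat non-canonical fibres or singular points of $\Xc$. There the flow can be collapsed even at the scale $e^{-t/2}$, and we leave the following open.

\begin{conjecture}
The conclusion of Corollary \ref{maincor} holds with no assumption on the fibres.
\end{conjecture}

The paper is organized as follows. Section 2 collects facts about holomorphic functions on admissible balls. The monotonicity formula is proved in \S3, the \L ojasiewicz inequality in \S4, and Theorem \ref{main2} in \S5. In \S6 we describe the flow near a canonical fibre at the scale of the fibres. In \S7 we extend (\ref{schauder}) to the collapsed scales and prove Theorem \ref{main1}.

\section{Basic estimates}

We write $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. Subscripts denote covariant derivatives in a unitary frame, and repeated indices are summed. Distances are normalized so that $\ddbar|z|^2$ gives the usual distance on $\C^n$. We put $d=d(x,\cdot)$ and $B_r=B(x,r)$, and let $\|F\|_r$ be the $L^2$ mean of $F$ over $B_r$.

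We freely use the standard consequences of a lower Ricci bound: volume and Laplacian comparison, the Sobolev, mean value and weak Harnack inequalities \cite{Sa}, the Cheng-Yau gradient estimate, and the cutoff functions and almost rigidity theorem of \cite{CC}. Let $r_h$ be the minimum of $1$ and the harmonic radius. It is $1$-Lipschitz. On non-collapsed balls with bounded Ricci curvature, Cheeger and Naber \cite{CN} give the interior estimate
\begin{equation}\label{codim}
\vol\{r_h\leq t\}\leq Ct^3 .
\end{equation}

\begin{proposition}[Donaldson-Sun, Liu-Sz\'ekelyhidi]\label{cones}
Let $(M_i,\omega_i,x_i)$ be $A$-admissible, $p_i\in B(x_i,1/2)$ and $r_i\to0$. Suppose that $(M_i,r_i^{-2}\omega_i,p_i)$ converges to a metric cone $\cC$, pointed at its vertex.
\begin{enumerate}
\item $\cC$ is a normal affine variety with coordinate ring $\bigoplus_k R_k$, where $R_k$ is the finite-dimensional space of holomorphic functions homogeneous of degree $k$. The degrees that occur form a discrete set of algebraic numbers in $\{0\}\cup[1,\infty)$, called the spectrum. An $L^2$ holomorphic function on a ball about the vertex is an orthogonal sum of homogeneous ones.
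\item Each element of $R_k$ is a locally uniform limit of holomorphic functions on the rescaled balls.
\item On each fixed rescaled ball there are K\"ahler potentials converging uniformly to the squared distance from the vertex.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is in \cite[\S2.3]{DS2}; see \cite[Theorem 1, Corollary 2]{LS} for bounded Ricci curvature in place of the Einstein condition. The statements there concern tangent cones. The proofs use only that $\cC$ is a cone and a non-collapsed limit of K\"ahler balls with $\ric\to0$; compare \cite{Su}.

Parts (2) and (3) are the H\"ormander constructions of \cite{DS1,DS2}, and we indicate why they apply. Since $M_i$ is Stein and $|\Omega|$ is bounded above and below, H\"ormander's estimate holds uniformly for the trivial bundle with curvature any positive multiple of $\omega_i$. The peak section $s$ of \cite[\S3]{DS1} therefore exists. Normalizing $-\log|s|^2$ gives uniformly bounded potentials on any prescribed ball, with a pseudoconvex sublevel set that contains this ball and lies in a larger fixed ball. On this set we graft a holomorphic function from the regular part of $\cC$ and solve a $\dbar$-equation, as in \cite[\S2.1]{DS2}. This gives (2). A limit of the potentials differs from the squared distance by a pluriharmonic function. Its homogeneous components are real parts of elements of the $R_k$, and subtracting approximations to them gives (3).
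\end{proof}

\begin{lemma}\label{jets}
There are $C,m,r_*>0$, depending only on $n$ and $A$, such that the following hold for $p\in B_{1/2}$ and $r\leq r_*$.
\begin{enumerate}
\item If $G$ is holomorphic on $B(p,r)$, there is a holomorphic $G'$ on $B(p,2r)$ with the same $1$-jet at $p$ and $\sup|G'|\leq C\sup|G|$.
\item For each unit vector $e\in T^{1,0}_pM$ there is a holomorphic $G$ on $B(p,r)$ with $|G|\leq1$ and $r|dG(e)|\geq C^{-1}\min(1,r_h(p)/r)^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By volume comparison and \cite{CC}, there are radii $r'\leq r/4$ and $r''\geq4r$, both comparable to $r$, at which the geometry about $p$ is as close to a cone as we wish. Proposition \ref{cones} and compactness give potentials $\phi',\phi''$ close to $d(p,\cdot)^2$ on $B(p,2r')$ and $B(p,2r'')$. They also give a holomorphic map $z$ on $B(p,2r')$ with $z(p)=0$, $|dz|\leq C/r$, and $|z|\geq1$ outside $B(p,r'/2)$.

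Let $\chi$ be a cutoff function of $\phi'$, equal to $1$ on $B(p,2r'/3)$ and supported in $B(p,r')$. For large $C$, the weight $(n+1)\chi\log|z|^2+Cr^{-2}\phi''$ has complex Hessian at least $r^{-2}\omega$. Solve $\dbar u=G\dbar\chi$ on $\{\phi''<r''^2\}$ with this weight. Integrability forces $u$ to vanish to second order at $p$, so $G'=\chi G-u$ proves (1).

Part (2) holds at a small multiple of the harmonic radius, by Proposition \ref{cones}(2) for $\cC=\C^n$. Iterating (1) gives the general case.
\end{proof}

\section{A monotonicity formula on conical necks}

In \S\S3--5 all manifolds are $A$-admissible. Let $\cV(r)$ be the Bishop-Gromov ratio of $B_r$, and set
$$r_j=2^{-j},\qquad \beta_j=\cV(r_{j+1})-\cV(r_j)+r_j .$$
Then $\beta_j>0$ and $\sum\beta_j\leq3$. A finite interval of integers $[a,b]$ is an \emph{$\epsilon_0$-neck} if $a\geq2/\epsilon_0$ and the sum of the $\beta_j$ over $[a-1/\epsilon_0,b+1/\epsilon_0]$ is at most $\epsilon_0$. For fixed $\epsilon_0$, every interval $[0,k]$ is a union of boundedly many disjoint necks and boundedly many other indices.

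Fix a neck. For $j\in[a,b]$, choose a K\"ahler potential $\phi_j$ on $B_{16r_j}$ that minimizes
$$\sigma_j=r_j^{-2}\fint_{B_{16r_j}}|\phi_j-d^2|$$
up to a factor $2$. By Proposition \ref{cones}, $\bar\sigma=\max\sigma_j$ tends to $0$ with $\epsilon_0$. By the gradient estimate, so does $r_j^{-2}\sup_{B_{8r_j}}|\phi_j-d^2|$. Put
$$\delta_j^2=\sum_{i\geq0}\vartheta^{|i-j|}\beta_i+\bar\sigma^2\vartheta^{j-a},\qquad \varepsilon_j=\sigma_j+\delta_j^2 .$$
The constant $\vartheta\in(1/2,1)$ is fixed in Corollary \ref{kcor}, and $\epsilon_0$ is then taken small. The constants before that corollary do not depend on $\vartheta$.

Let $\Theta_j$ solve $\Delta\Theta_j=n$ on $B_{16r_j}$ with boundary values $d^2$.

\begin{lemma}\label{basic}
Rescale so that $r_j=1$. Let $\Theta=\Theta_j$, let $\phi$ be a convex combination of $\phi_j$ and $\phi_{j+1}$, and let $q=|\partial\phi|^2-\phi$. Then $\|\Theta-d^2\|_{W^{1,1}(B_{16})}\leq C\delta_j^2$, and on $B_3$,
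\begin{gather}
\big\||\partial\Theta|^2-\Theta\big\|_{L^1}+\|\nabla(\Theta-d^2)\|_{L^2}^2+\|\Theta_{ik}\|^2_{L^2}\leq C\delta_j^2,\label{theta}\\
\sup|\phi_{j+1}-\phi_j|+\|\phi-\Theta\|_{C^1}+\|q\|_{L^1}+\sup q\leq C\varepsilon_j,\label{phi}
\end{gather}
and $\|\phi_{ik}\|_{L^2}\leq C(\delta_j+\varepsilon_j)$.
\end{lemma}

\begin{proof}
We have $\int_{B_r}(n-\Delta d^2)=-\frac12r^{2n+1}\partial_r(r^{-2n}\vol B_r)$. Together with Laplacian comparison, this bounds the total mass of $n-\Delta d^2$ on $B_{16}$ by $C\delta_j^2$. The $W^{1,1}$ bound follows from the $L^1$ bound for the gradient of the Green function. Since $\Theta$ is locally uniformly Lipschitz and $|\partial d^2|^2=d^2$, it gives the first two terms of (\ref{theta}). For the third, integrate
$$\Delta(|\partial\Theta|^2-\Theta)=|\Theta_{ik}|^2+|\ddbar\Theta-\omega|^2+\ric(\partial\Theta,\dbar\Theta)$$
against a cutoff function.

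The functions $\phi-\Theta$ and $\phi_{j+1}-\phi_j$ are harmonic, with $L^1$ norm at most $C\varepsilon_j$ on $B_8$. This gives the remaining bounds except the one for $\sup q$. That one follows from the mean value inequality, since $\Delta q\geq-C\delta_j^2$.
\end{proof}

For a real harmonic function $h$ on $B_{2r_j}$, define
$$N_j(h)^2=r_j^{-2n-8}\inf_P\int_{\{\phi_j<r_j^2\}\cap B_{2r_j}}(h-P)^2\,(r_j^2-\phi_j)^2,$$
where $P$ runs over the real pluriharmonic functions on the domain of integration. The power of $r_j$ corresponds to quadratic growth.

\begin{proposition}\label{mono}
For every such $h$,
\begin{equation}\label{mono1}
N_{j+1}(h)\leq e^{C\varepsilon_j}N_j(h).
\end{equation}
For $h=\phi_j-\Theta_j$ we have the stronger inequality
\begin{equation}\label{mono2}
N_{j+1}(h)\leq\exp\Big(C\varepsilon_j-c\min\big(1,\delta_j^{-4}N_{j+1}(h)^4\big)\Big)N_j(h).
\end{equation}
\end{proposition}

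\begin{proof}
Take $r_j=1$ and drop the index from $\delta_j$, $\varepsilon_j$ and $\Theta_j$. For $\rho\in[1/4,1]$ let
$$\phi=\phi_j+\tfrac43(1-\rho)(\phi_{j+1}-\phi_j),\qquad\tau=\rho-\phi .$$
Then $\partial_\rho\tau=1+O(\varepsilon)$. All integrals are over the Stein domain $\{\tau>0\}\cap B_2$. Let $H(\rho)=\inf_P\int(h-P)^2\tau^2$. This is increasing in $\rho$, and we may assume that it is positive. Let $u$ be the minimizing function $h-P$, divided by $\sqrt H$. It is harmonic, has norm one in $L^2(\tau^2)$, and is orthogonal to the holomorphic functions.

\step1 We use the twisted H\"ormander estimate (see \cite{MV}). Let $\eta,\lambda$ be bounded positive smooth functions on a Stein manifold, and suppose that
$$\eta(\ddbar\psi+\ric)-\ddbar\eta-\lambda^{-1}\sqrt{-1}\partial\eta\wedge\dbar\eta\geq K\omega .$$
Then each $\dbar$-closed $(0,1)$-form $\gamma$ equals $\dbar f$ for some $f$ with $\int|f|^2(\eta+\lambda)^{-1}e^{-\psi}\leq K^{-1}\int|\gamma|^2e^{-\psi}$.

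With $e^{-\psi}=\tau^3$, $\eta=\tau$ and $\lambda=\tau/3$, we may take $K=4-C\delta^2$. Thus the Hermitian form
$$\cQ(f)=\frac{1+C\delta^2}{3}\int|\dbar f|^2\tau^3-\int|f^\perp|^2\tau^2$$
is nonnegative, where $f^\perp$ is the part of $f$ orthogonal to the holomorphic functions.

Using $u$ as a competitor for smaller $\rho$ gives, for almost every $\rho$,
\begin{equation}\label{Hprime}
H'/H\geq2(1-C\varepsilon)\int u^2\tau .
\end{equation}
Integrate $\Delta u^2=2|\dbar u|^2$ against $(\tau-t)_+^3$ and let $t\to0$. Since $|\partial\phi|^2\leq\rho-\tau+C\varepsilon$, we get
$$\frac23\int|\dbar u|^2\tau^3=\int u^2\big(2\tau|\partial\phi|^2-n\tau^2\big)\leq2\rho(1+C\varepsilon)\int u^2\tau-(n+2).$$
It follows that
\begin{equation}\label{diss}
\cD(\rho):=\rho H'/H-(n+4)+C\varepsilon\geq\cQ(u)\geq0 .
\end{equation}
Integrating in $\rho$ proves (\ref{mono1}).

\step2 Suppose that $\cD(\rho)$ is smaller than a small constant, and put $\gamma=\cD^{1/2}+\delta^2$. By (\ref{Hprime}), $\int u^2\tau\leq C$. So at least half of $\int u^2\tau^2$ comes from $\{\tau\geq c_1\}$, for a fixed $c_1>0$. On each set $\{\tau\geq c\}$, the function $u$ is bounded in $C^1$ and in $W^{2,2}$.

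Let $p=\phi_iu_{\bar i}-u$. For compactly supported $f$, integration by parts gives
$$\cQ(u,f)=\int p\bar f\tau^2+O(\delta^2)\|f\|_{W^{1,2}}.$$
By the Cauchy-Schwarz inequality for $\cQ$,
\begin{equation}\label{weak}
\Big|\int p\bar f\Big|\leq C(c)\gamma\|f\|_{W^{1,2}}\qquad\text{if } f\text{ is supported in }\{\tau\geq c\}.
\end{equation}
Because $\phi$ is a potential,
$$p_{\bar k}=\phi_iu_{\bar i\bar k},\qquad p_k=\phi_{ik}u_{\bar i}+\phi_iu_{\bar ik}-u_k .$$

Let $\chi=\chi(\phi)$ be a fixed cutoff function, equal to $1$ on $\{\tau\geq c_1\}$ and supported in $\{\tau>0\}$. The first identity and two integrations by parts give
\begin{equation}\label{u20}
\int\chi|u_{ik}|^2=\int\chi''p\,\phi_{\bar k}u_k+O(\delta^2)\leq C\gamma .
\end{equation}
Taking $f=\chi u$ in (\ref{weak}) shows that $\int\chi|\partial u|^2\geq c$. Pairing the second identity with $\chi u_{\bar k}$ gives
$$\int\chi|\partial u|^2\leq C\Big(\gamma+\|\phi_{ik}\|_{L^2}+\int\chi|u_{i\bar k}|\Big).$$
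Hence
\begin{equation}\label{u11}
\int\chi|u_{i\bar k}|^2\geq c .
\end{equation}

\step3 Now let $h=\phi_j-\Theta$, so that $\ddbar\Theta-\omega=-\sqrt H\,\ddbar u$. Since $\Delta\Theta$ is constant and $u$ is harmonic, for a cutoff function $\chi(\Theta)$ we have
\begin{multline*}
\int\chi(\Theta)\Big((\Theta_{i\bar k}-g_{i\bar k})u_{k\bar i}+\Theta_{ik}u_{\bar i\bar k}\Big)\\
=\int\big(|\partial\Theta|^2-\Theta\big)\chi''(\Theta)\Theta_iu_{\bar i}+O(\delta^2).
\end{multline*}
The right side is $O(\delta^2)$ by (\ref{theta}). As $\Theta-\phi$ is uniformly small, we may choose $\chi(\Theta)$ between two cutoff functions as in Step 2. Then (\ref{theta}), (\ref{u20}) and (\ref{u11}) give
$$\sqrt H\leq C\delta(\cD^{1/4}+\delta).$$
Therefore, whether or not $\cD$ is small, $\cD\geq c\min(1,H^2\delta^{-4})-C\delta^4$. Since $H(\rho)\geq H(1/4)$, integrating (\ref{diss}) proves (\ref{mono2}).
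\end{proof}

\begin{corollary}\label{kcor}
Let $k_j=N_j(\phi_j-\Theta_j)$. If $\vartheta$ is close enough to $1$, then along the neck
$$k_j+\varepsilon_j\leq C\delta_j,\qquad\sigma_{j+5}\leq C(k_j+\delta_j^2),\qquad k_{j+1}+c\,\frac{k_{j+1}^5}{\delta_j^4}\leq k_j+C\delta_j^2 .$$
\end{corollary}

\begin{proof}
For the second inequality, subtract from $\phi_j$ the pluriharmonic function that realizes $k_j$ and restrict to $B_{r_j/2}$.

The difference $\phi_{j+1}-\phi_j$ is pluriharmonic. The difference $\Theta_{j+1}-\Theta_j$ is harmonic, of size $C\delta_j^2r_j^2$. Hence
$$|k_{j+1}-N_{j+1}(\phi_j-\Theta_j)|\leq C\delta_j^2 .$$
Distinguishing whether or not $N_{j+1}(\phi_j-\Theta_j)\geq\delta_j$, we get $k_{j+1}\leq(1-c)k_j+C\delta_j$ from (\ref{mono2}). Choose $\vartheta^{1/2}>1-c/2$. Since $k_a\leq C\delta_a$ and $\delta_{j+1}\geq\vartheta^{1/2}\delta_j$, induction gives $k_j\leq C\delta_j$, and then $\varepsilon_j\leq C\delta_j$. Inserting these bounds in (\ref{mono2}) gives the last inequality.
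\end{proof}

\section{A \L ojasiewicz inequality for the volume ratio}

\begin{proposition}\label{loj}
Consider a sequence of $\epsilon_0$-necks with $\epsilon_0\to0$. Suppose that they contain intervals $[j_0-\ell,j_0+\ell]$ with
$$\ell\to\infty,\qquad j_0\geq3\ell,\qquad\sum_{|j-j_0|\leq\ell}\delta_j^2\leq C\ell^{-3},\qquad\cV(r_{j_0})\to\cV_\infty .$$
Then $|\cV(r_{j_0})-\cV_\infty|\leq\ell^{-1.9}$ along a subsequence.
\end{proposition}

\begin{proof}
We suppress the index of the sequence and pass to subsequences freely. Constants may depend on the sequence, but not on the index. On the interval, $\sum\delta_j\leq C/\ell$, and $\cV$ varies by at most $C\ell^{-3}$.

\step1 \emph{Holomorphic functions of bounded growth.} This step follows \cite[\S3]{DS2}. Every sequence of scales $r_j$ in the interval subconverges to a cone, and all these cones have the same spectrum. Indeed, by Proposition \ref{cones}, the singular values of the restriction of holomorphic functions from $B_{r_j}$ to $B_{r_j/2}$ converge to the numbers $2^{-k}$, with $k$ in the spectrum counted with multiplicity. Consecutive scales have the same limits. So, once the top scale converges, the limit values of any one singular value form an interval. This interval is countable, and hence is a point.

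Fix $D$ outside the spectrum and put $R_{<D}=\bigoplus_{k<D}R_k$. Let $V$ be a space of holomorphic functions that converges to $R_{<D}$ at the top scale. On a cone, $\log\|F\|_r$ is convex in $\log r$, and it is never affine of slope $D$. By compactness, the inequality $\|F\|_{r/2}\geq2^{-D}\|F\|_r$ therefore passes from each scale to the next smaller one. So $V$ converges to $R_{<D}$ along every sequence of scales. By compactness again, for some $\gamma>0$,
\begin{equation}\label{gap}
\|F\|_{r/2}\geq2^{-D+\gamma}\|F\|_r,\qquad\|G\|_{r/2}\leq2^{-D}\|G\|_r
\end{equation}
for all $F\in V$ and all holomorphic $G$ orthogonal to $V$ on $B_r$.

Let $\xi F=F_i\,(d^2)_{\bar i}$. Let $h_j$ be the largest distance from $\xi F$ to $V$ in the norm $\|\cdot\|_{r_j}$, over unit vectors $F\in V$. By (\ref{theta}), $\xi F$ is within $C\delta_j$ of $F_i\Theta_{\bar i}$. At the scale $r_j$, the $\dbar$ of this function is $O(\delta_j)$ in $L^2$. By H\"ormander's estimate on $\{\phi_j<4r_j^2\}$, $\xi F$ is within $C\delta_j$ of a holomorphic function. So (\ref{gap}) gives $h_{j+1}\leq2^{-\gamma}h_j+C\delta_j$, and
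\begin{equation}\label{hsum}
\sum_{|j-j_0|\leq0.9\ell}h_j\leq C/\ell .
\end{equation}

\step2 \emph{An almost homogeneous basis.} Rescale so that $r_{j_0}=1$, and fix a cutoff function $\chi$ on $[0,\infty)$. For $|s|\leq\ell/2$ define on $V$
$$\langle F,G\rangle_s=e^{-2ns}\int F\bar G\,\chi(e^{-2s}d^2),\qquad\langle T_sF,G\rangle_s=\langle\xi F,G\rangle_s ,$$
and write $|F|_s$ for the norm. Integration by parts shows that $T_s$ is self-adjoint and that
$$\partial_s\langle F,G\rangle_s=2\langle T_sF,G\rangle_s+O(\delta^2)|F|_s|G|_s .$$
Here $\delta$ and $h$ are taken at the scale $e^s$, and the error comes from $n-\Delta d^2$. Differentiating $\langle\xi F-T_sF,G\rangle_s=0$ gives $|\partial_sT_s|\leq Ch$. Hence $\nu=\langle T_sF,F\rangle_s/|F|_s^2$ satisfies
\begin{equation}\label{freq}
\partial_s\log|F|_s=\nu+O(\delta^2),\qquad\partial_s\nu=2\,\frac{|T_sF-\nu F|_s^2}{|F|_s^2}+O(h+\delta^2).
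\end{equation}
By (\ref{hsum}), $\log|F|_s$ differs from a convex function by $O(1)$. Also $\tr T_s$ varies by $O(1/\ell)$, so the logarithm of the Gram determinant differs from an affine function by $O(1)$.

Choose a basis $e_b$ of $V$ that is orthogonal at both endpoints $s=\pm\ell/2$. Normalize it, and define $\mu_b$, so that $|e_b|_s=e^{\mu_bs}$ at the endpoints. Convexity gives $|e_b|_s\leq Ce^{\mu_bs}$. In view of the determinant, $\{e^{-\mu_bs}e_b\}$ is then uniformly equivalent to an orthonormal basis for every $s$. By (\ref{freq}), the function $\nu$ of $e_b$ equals $\mu_b+O(1/\ell)$ for $|s|\leq\ell/4$, and
$$\int_{-\ell/4}^{\ell/4}\frac{|T_se_b-\mu_be_b|_s^2}{|e_b|_s^2}\,ds\leq\frac C\ell .$$
So there is an $s_0\in[-\ell/4,\ell/4]$ at which these integrands and $\delta$ are $O(\ell^{-2})$. By Chebyshev's inequality and a diagonal argument, one $s_0$ serves for a whole sequence of values $D\to\infty$, with constants depending on $D$.

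Rescale so that $s_0=0$, and renormalize the $e_b$ and $\Omega$. Let $\cC$ be the limit cone at this scale. From now on, estimates hold on each fixed ball unless stated otherwise. We have
\begin{equation}\label{eigen}
\|\xi e_b-\mu_be_b\|_{L^2}\leq C/\ell .
\end{equation}
So the $e_b$ converge to a homogeneous basis of $R_{<D}$, of degrees $\mu_b^\infty=\lim\mu_b$. By Lemma \ref{basic} and Corollary \ref{kcor}, there is a potential $\phi$ with
\begin{equation}\label{goodphi}
\|\phi-d^2\|_{W^{1,2}}+\|\phi_{ik}\|_{L^2}+\big\||\partial\phi|^2-\phi\big\|_{W^{1,2}}\leq C\ell^{-2}.
\end{equation}

\step3 \emph{Almost exact homogeneous relations.} Choose a large $D_0$ outside the spectrum such that $R_{<D_0}$ generates the coordinate ring of $\cC$. Then choose $D>(n+1)D_0$ such that the relations are generated in degree less than $D$. Let $z=(z_1,\dots,z_N)$ consist of the $e_b$ with $0<\mu_b^\infty<D_0$.

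We claim that for every unit vector $e\in T^{1,0}_pM$,
\begin{equation}\label{immersion}
|dz(e)|\geq c\,r_h(p)^m .
\end{equation}
Let $p\in B_{R/8}$, and let $a(R)$ be the norm of $G\mapsto dG(e)$ on holomorphic functions, with respect to $\|\cdot\|_R$. Lemma \ref{jets} gives $a(R/2)\leq C_0a(R)$ with $C_0=C_0(n,A)$, and $a(R)\geq c\,r_h(p)^m$. Project $G$ to the span of $1$ and the $z_a$. As in (\ref{gap}), we obtain $a(R)\leq C|dz(e)|+2^{-D_0}a(R/2)$. This proves the claim once $2^{D_0}\geq2C_0$.

Next let $G$ be holomorphic with $\|G\|_r\leq Cr^w$ for $|\log r|\leq\ell/4$, where $\lim w<D$. Then
\begin{equation}\label{expand}
G=\sum c_be_b+O(e^{-c\ell}),\qquad|c_b|\leq Ce^{-c\ell|w-\mu_b|}.
\end{equation}
To see this, let $L$ be a power of $2$ comparable to $e^{\ell/4}$. By (\ref{gap}), the distance from $G$ to $V$ on $B_r$ is at most $Cr^DL^{w-D}$. So the $b$-th coefficients of the projections of $G$ to $V$ on $B_r$ and on $B_{r/2}$ differ by at most $Cr^{D-\mu_b}L^{w-D}$. Let $c_b$ be the coefficients for $r=1/L$. Summing over scales gives the error term and $|c_b|\leq CL^{w-\mu_b}$. The bound for $\|G\|_{1/L}$ gives $|c_b|\leq CL^{\mu_b-w}$.

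For a set $I$ of $n$ indices, let $J_I=dz_I/\Omega$. Fix $I_0$ such that $J_{I_0}$ has a nonzero limit. We apply (\ref{expand}) to the nonconstant monomials $z^\alpha$ of limiting degree less than $D$, and to $z_1J_{I_0}$. Introduce variables $\lambda=(\lambda_b)$, and give these functions the affine weights
$$w(\lambda)=\sum_a\alpha_a\lambda_a,\qquad w(\lambda)=\lambda_1+\sum_{a\in I_0}\lambda_a-n .$$
Their growth rates are $w(\mu)$.

Put $\epsilon=1/100$. Call a quantity \emph{negligible} if it is $O(\exp(-c\ell^\epsilon))$ for some $c>0$. Call one of the finitely many affine forms $w(\lambda)-\lambda_b$ \emph{small} if its absolute value at $\mu$ is at most $\ell^{-1+\epsilon}$. We may assume that the set of small forms is constant along the sequence. Their common zero set $\fa$ is a rational affine space, and
$$\mu^\infty\in\fa,\qquad\dist(\mu,\fa)\leq C\ell^{-1+\epsilon}.$$
From now on, weights are regarded as functions on $\fa$. By (\ref{expand}), each of our functions is a combination of the $e_b$ of the same weight, up to a negligible error.

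For each weight this gives a bounded linear map from formal polynomials of that weight to the span of the $e_b$ of that weight. Its limit is onto, because $z$ generates the coordinate ring. So the kernels converge. We conclude the following.
\begin{enumerate}
\item[(a)] The ideal of $\cC\subset\C^N$ has generators that are homogeneous for every $\lambda\in\fa$. Each is a limit of polynomials $F$ of the same weight for which $F(z)$ is negligible.
\item[(b)] Up to a negligible error, $z_1J_{I_0}$ is a polynomial in $z$ of weight $\lambda_1+\sum_{I_0}\lambda_a-n$, with bounded coefficients.
\end{enumerate}

\step4 \emph{Almost holomorphic vector fields.} Let $\lambda\in\fa$ lie in a small fixed neighborhood of $\mu^\infty$. Let $\zeta_I$ be the meromorphic vector field with $\zeta_Iz_a=\lambda_az_a$ for $a\in I$. By Cramer's rule, $Y_I=J_I\zeta_I$ is a bounded holomorphic vector field, defined even if $J_I\equiv0$.

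Take a small ball about a regular point of $\cC$ at which $z_1J_{I_0}\neq0$. On it, differentiate (a) and (b) and use Euler's identity. The differentials of the relations have rank $N-n$, so $\zeta_{I_0}z_a-\lambda_az_a$ is negligible for all $a$. Also $\dv\zeta_{I_0}=\sum_{I_0}\lambda_a-\zeta_{I_0}\log J_{I_0}$ equals $n$ up to a negligible error. Divergences may be taken with respect to $\Omega$ or to the metric, since $\nabla\log|\Omega|$ is negligible at our scale. Consequently the bounded holomorphic tensors
\begin{equation}\label{tensors}
Y_Iz_a-\lambda_az_aJ_I,\qquad J_IY_{I'}-J_{I'}Y_I,\qquad J_I\dv Y_I-Y_IJ_I-nJ_I^2
\end{equation}
are negligible on this ball. The logarithms of their norms have Laplacian at least $-1$. By the weak Harnack inequality, they are negligible on every fixed ball.

Let $t=\ell^{-20n-2}$. On $\{r_h>t\}$ define
$$\zeta=\sum_I\bar J_IY_I\Big/\sum_I|J_I|^2 .$$
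By (\ref{immersion}), the denominator is at least a fixed power of $1/\ell$. So (\ref{tensors}) shows that $\dbar\zeta$, $\zeta z_a-\lambda_az_a$ and $\dv\zeta-n$ are negligible there. In particular $|\zeta|\leq Cr_h^{-m}$.

We claim that $|\zeta|\leq C$ on $\{r_h\geq\ell^{-10}\}$. On $\{r_h>t\}$ set
$$W=\max\Big\{\log(1+|\zeta_I|^2)+\frac{\log|J_I|}{\log\ell}\ :\ |J_I|>\exp(-\ell^{\epsilon/2})\Big\}.$$
The fields $\zeta_I$ that occur agree with $\zeta$ up to a negligible error. Hence $W=\log(1+|\zeta|^2)+O(1)$, and the maximum is never attained by an index near the threshold. It follows that $\Delta W\geq-1$.

Let $\pi$ be the capacity potential of $\{r_h\leq2t\}\cap\overline{B_{2R}}$ in $B_{4R}$. By (\ref{codim}), a cutoff function of $r_h/t$ has energy at most $Ct$, so $\int\pi^2\leq Ct$. The mean value inequality gives $\pi\leq C/\ell$ on $B_R\cap\{r_h\geq\ell^{-10}\}$. For large $C$, the function $(W-C\pi\log\ell)_+$ extends by zero to $B_{2R}$ with Laplacian at least $-1$. Its integral is at most $C\int\log(2/r_h)\leq C$. So it is bounded on $B_R$, which proves the claim.

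Multiply $\zeta$ by a cutoff function that vanishes on $\{r_h\leq\ell^{-10}\}$ and equals $1$ outside $E_0=\{r_h\leq2\ell^{-10}\}$. Then $\vol E_0\leq C\ell^{-30}$, and
\begin{equation}\label{zeta}
|\zeta|\leq C,\qquad\|\dbar\zeta\|_{L^2}+\|\zeta z_a-\lambda_az_a\|_{L^2}+\|\dv\zeta-n\|_{L^2}\leq C\ell^{-5}.
\end{equation}

\step5 \emph{Comparison with the radial field.} Suppose in this step that $|\lambda-\mu|\leq C\ell^{-1+\epsilon}$. Put $\eta=\ell^{-1+2\epsilon}$ and $Z=\zeta-\nabla^{1,0}\phi$. By (\ref{eigen}), (\ref{goodphi}) and (\ref{zeta}), $Z$ is bounded and
$$\|\dbar Z\|_{L^2}+\|dz(Z)\|_{L^2}\leq C\ell^{-1+\epsilon}.$$
On $\{r_h\geq\ell^{-\epsilon/m}\}$ we estimate $Z$ by (\ref{immersion}). On the complement we use (\ref{codim}), the H\"older and Sobolev inequalities, and the Bochner formula, which bounds $\nabla Z$ locally in $L^2$ by $Z$ and $\dbar Z$. The result is
$$\|Z\|_{L^2(B_R)}\leq C\eta+C\ell^{-c}\|Z\|_{L^2(B_{R+1})},$$
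with $c>0$ independent of $R$. Finitely many iterations give $\|Z\|_{W^{1,2}}\leq C\eta$. With (\ref{goodphi}), we obtain
\begin{equation}\label{mclose}
\|\zeta\phi-\phi\|_{W^{1,2}}\leq C\eta .
\end{equation}

\step6 \emph{Residues.} Let $\chi$ be a cutoff function equal to $1$ near $x$. For a $(1,0)$-form $\theta$ defined near the support of $d\chi$, put
$$\operatorname{Res}\theta=c_n\int\dbar\chi\wedge\theta\wedge(\dbar\theta)^{n-1},$$
normalized so that $\partial\log|z|^2$ on $\C^n$ has residue $1$. By Stokes' theorem,
\begin{equation}\label{transg}
\operatorname{Res}\theta_1-\operatorname{Res}\theta_0=c_n\sum_{k=0}^{n-1}\int\dbar\chi\wedge(\theta_1-\theta_0)\wedge(\dbar\theta_0)^k\wedge(\dbar\theta_1)^{n-1-k}.
\end{equation}
Replacing $\chi$ by $\tilde\chi$ changes the residue by a multiple of $\int(\chi-\tilde\chi)(\dbar\theta)^n$.

Suppose that at some point the $\theta_i$ and $\dbar\theta_i$ are bounded, while $\theta_i(\zeta)-1$ and $\iota_\zeta\dbar\theta_i$ are negligible. Then $|\zeta|\geq c$, and contraction with $\zeta$ shows that all these top-degree integrands are negligible at that point. Outside $E_0$, this applies to
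$$\theta_\lambda=|z|^{-2}\sum_a\lambda_a^{-1}\bar z_a\,dz_a .$$
So $\operatorname{Res}\theta_\lambda$ is independent of the cutoff, up to $O(\ell^{-30})$. Use $\chi(|z|^2)$, and let $G(t)=-\int_t^\infty\chi'(s)s^{-n}ds$. Integrating by parts gives
$$\operatorname{Res}\theta_\lambda=f(\lambda):=\sum_I\frac{c_I}{\prod_{a\in I}\lambda_a},\qquad c_I=c'_n\int G(|z|^2)|dz_I|^2\geq0 .$$
We may assume that the $c_I$ converge, so that $f\to f_\infty$. Every index $a$ belongs to some $I$ with $\lim c_I>0$. Hence $f_\infty$ has positive definite Hessian in $(\lambda_1,\dots,\lambda_N)$. Only these variables matter below, and we replace $\fa$ by its projection to them.

Let $\lambda\in\fa$ be a fixed rational point. By (a), there are $\lambda$-homogeneous polynomials $P=(P_1,\dots,P_n)$, of a common weight $w$, with no common zero on $\cC\setminus\{0\}$. The preceding remarks apply to the form $w^{-1}\partial\log|P(z)|^2$. Its residue is $w^{-n}$ times an integer, namely the degree of $P(z)$ over a ball of $\C^n$. So $w^nf(\lambda)$ is within $O(\ell^{-30})$ of an integer, and this integer is eventually constant. The functions $(f-f_\infty)|_\fa$ lie in a fixed finite-dimensional space, on which evaluation at finitely many rational points is injective. Therefore
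\begin{equation}\label{quant}
|f-f_\infty|\leq C\ell^{-30}\qquad\text{on }\fa\text{ near }\mu^\infty .
\end{equation}

Now let $\lambda$ be as in Step 5, and use the cutoff $\chi(\phi)$. Let $\Pi$ be the retraction of $\C$ to a small fixed disc about $0$, and put
$$u=\phi+\Pi(\zeta\phi-\phi),\qquad\theta_0=\partial\phi/u .$$
By (\ref{mclose}), the set $E=E_0\cup\{u\neq\zeta\phi\}$ has volume at most $C\eta^2$. Outside $E$ we have $\theta_0(\zeta)=1$ and $\iota_\zeta\dbar\theta_0=\pm\theta_0(\dbar\zeta)$. Also $\dbar\theta_0$ is bounded there, because $\phi$ is a potential. So the integrand of (\ref{transg}) for $\theta_0$ and $\theta_\lambda$ is negligible outside $E$. On $E$ it contains $\dbar u$ at most once, so it is bounded by $C(1+|\nabla(\zeta\phi-\phi)|)$. Thus $f(\lambda)=\operatorname{Res}\theta_0+O(\eta^2)$.

Write $\cV=\cV(r_{j_0})$. Normalize the volume form by a dimensional constant so that, by (\ref{goodphi}), $\int F(\phi)=\cV\int F(t)t^{n-1}dt+O(\ell^{-2})$ for each fixed test function $F$. Then
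$$\operatorname{Res}\theta_0=-\int\chi'(\phi)|\partial\phi|^2u^{-n}=\cV+n\int\chi'(\phi)\phi^{-n}(\zeta\phi-\phi)+O(\eta^2).$$
The last integral is $O(\ell^{-2})$. Indeed, by (\ref{zeta}),
$$\int\chi'(\phi)\phi^{-n}\zeta\phi=-\int G(\phi)\dv\zeta=-\cV+O(\ell^{-2})=\int\chi'(\phi)\phi^{1-n}+O(\ell^{-2}).$$

\step7 \emph{Conclusion.} Let $\lambda'$ be the point of $\fa$ nearest to $\mu$. By Step 6, $|f_\infty-\cV|\leq C\eta^2$ on the ball of radius $\ell^{-1+\epsilon}$ about $\lambda'$ in $\fa$. So the gradient of $f_\infty|_\fa$ at $\lambda'$ is $O(\ell^{-1+3\epsilon})$. In the limit, $\mu^\infty$ is a critical point of $f_\infty|_\fa$ with value $\cV_\infty$. It is nondegenerate, so $|\lambda'-\mu^\infty|\leq C\ell^{-1+3\epsilon}$. Hence $|\cV-\cV_\infty|\leq C\ell^{-2+6\epsilon}$, which proves the proposition.
\end{proof}

\section{The Schauder estimate}

\begin{proposition}\label{summable}
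If $\epsilon_0=\epsilon_0(n,A)$ is small, then $\sum_{j=a}^b\varepsilon_j\leq C(n,A)$ on every $\epsilon_0$-neck.
\end{proposition}

\begin{proof}
Let $K(S)=\sum_{j=a+S}^{b-S}\beta_j$ and $K'=\max(K(S),1/S)$. We claim that for $\epsilon_0$ small and $S\geq S_0$,
\begin{equation}\label{decay}
K(2S)\leq(K'/S)^{0.45}.
\end{equation}
Otherwise there are counterexamples with $\epsilon_0\to0$ and $S\to\infty$. Let $\ell=\lfloor(S/K')^{1/4}\rfloor\leq S^{1/2}$. The sum of $\delta_j^2$ over the middle half of $[a+S,a+2S]$ is at most $CK'$. So this middle half contains an interval as in Proposition \ref{loj}. The same holds for $[b-2S,b-S]$, with the same limit $\cV_\infty$. Thus $K(2S)\leq2\ell^{-1.9}+2^{-S}$ along a subsequence, a contradiction.

Starting from $K\leq1$, three applications of (\ref{decay}) give $K(S)\leq CS^{-0.7}$. The same bound holds for the corresponding sum of the $\delta_j^2$.

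Consider a block of indices whose distance from the nearer end of the neck lies between $4S$ and $8S$. On it, $\sum\delta_j\leq CS^{0.15}$. Among the $S$ indices preceding the block there is one with $k_j\leq C\delta_j\leq CS^{-0.85}$. Summing the last inequality of Corollary \ref{kcor} from that index gives $\sum k_j^5\delta_j^{-4}\leq CS^{-0.7}$ on the block. By H\"older's inequality,
$$\sum k_j\leq\Big(\sum k_j^5\delta_j^{-4}\Big)^{1/5}\Big(\sum\delta_j\Big)^{4/5}\leq CS^{-0.02}.$$
Now sum over dyadic $S$ and use $\sigma_{j+5}\leq C(k_j+\delta_j^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Assume that the sum of the norms on the right of (\ref{schauder}) is $1$. Let
$$E_j=r_j^{-2}\inf_P\sup_{B_{r_j}}|v-P|,$$
with $P$ pluriharmonic. Trivially $E_{j+1}\leq4E_j$.

On a neck, solve $\Delta\gamma_j=\Delta v-\Delta v(x)$ on $B_{4r_j}$ with $|\gamma_j|\leq Cr_j^{2+\alpha}$. The function
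$$v_j=v-\gamma_j-n^{-1}\Delta v(x)\,\phi_j$$
is harmonic, and (\ref{mono1}) gives
$$N_{j+1}(v_{j+1})\leq e^{C\varepsilon_j}N_j(v_j)+Cr_j^\alpha .$$
Also $N_j(v_j)\leq C(E_{j-1}+1)$ and $E_{j+2}\leq C(N_j(v_j)+1)$. By Proposition \ref{summable}, $E_j+1$ grows by at most a bounded factor along a neck. There are boundedly many necks and other indices, so $\sup_jE_j\leq C$.

The metric is smooth at $x$. Letting $j\to\infty$, we obtain $|\ddbar v|(x)\leq C$.
\end{proof}

\section{The flow near a canonical fibre}

We pass to the unnormalized flow $\partial_T\omega=-\ric(\omega)$, with $T=e^t-1$. Write
$$\omega=\omega_0+T\chi+\ddbar\varphi,\qquad\dot\varphi=\log(\omega^n/dV).$$
From now on $\chi$ is the pullback of a K\"ahler form on $\Xc$, and $dV$ is a smooth volume form with $\ddbar\log dV=\chi$. The estimates of Song and Tian \cite{ST3} say that for $T\geq1$,
\begin{equation}\label{ST}
|\dot\varphi-\kappa\log T|+T\big(|\nabla\dot\varphi|^2+\tr_\omega\chi+|\sR|\big)\leq C .
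\end{equation}

Under this scalar curvature bound, Bamler's volume estimates \cite{Ba} apply; see \cite[\S3]{JS}. For $r\leq c\sqrt T$ and $K\geq1$, they show that $\vol B(p,Kr)$ is comparable, with constants depending on $K$, to $r^{2n}$ times the exponential of the pointed Nash entropy at scale $r$. The entropy is monotone in the scale. So for $r'\leq r$,
\begin{equation}\label{doubling}
\begin{gathered}
\vol B(p,Kr)\leq C(K)\vol B(p,r),\\
r'^{-2n}\vol B(p,r')\geq c\,r^{-2n}\vol B(p,r).
\end{gathered}
\end{equation}

Fix a canonical fibre $X_{y_0}$ and a small coordinate ball $U$ about $y_0$, which we shrink as needed. Put
$$m=n-\kappa,\qquad\cJ=|d\Phi_1\wedge\dots\wedge d\Phi_\kappa|_{\omega_0},\qquad\mu_y=\cJ^{-2}\omega_0^m|_{X_y}.$$
Over a curve, estimates of the kind proved in this section are due to Y.~Li \cite{Li1,Li2} for Ricci-flat metrics. Fibre diameter bounds for the flow over a curve are in \cite{GPSS}. We need a base of any dimension.

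\begin{lemma}\label{fibres}
There are $c,C>0$ such that for every smooth fibre $X_y$ over $U$, and every $\omega_0$-plurisubharmonic function $\psi$ on it with $\sup\psi=0$,
$$\int_{X_y}\cJ^{-c}d\mu_y\leq C,\qquad\int_{X_y}e^{-c\psi}\omega_0^m\leq C .$$
\end{lemma}

\begin{proof}
Since $X_{y_0}$ has canonical singularities, $\int\cJ^{-3b}d\mu_{y_0}<\infty$ for some $b>0$. The Ohsawa-Takegoshi-Manivel theorem \cite{De} locally extends the function $1$ from $X_{y_0}$ to a holomorphic $F$ with
$$\int\frac{|F|^2\cJ^{-3b}}{|\Phi-y_0|^{2\kappa}(\log|\Phi-y_0|)^2}\,dV<\infty .$$
Hence $|\Phi-y_0|^{-2\kappa+b/3}\cJ^{-2b}$ is in $L^p$ near $X_{y_0}$, for some $p>1$. By the effective semicontinuity theorem of Demailly and Koll\'ar \cite[Theorem 0.2]{DK},
$$\int_{\Phi^{-1}(U)}|\Phi-y|^{-2\kappa+b/3}\cJ^{-2b}\,dV\leq C\qquad\text{for all } y\text{ near }y_0 .$$

Where $\cJ$ is comparable to a small number $s$, the horizontal lifts of the coordinate fields of $U$ have size $O(s^{-1})$ and derivative $O(s^{-2})$. If $|y'-y|\leq s^3$, their flow carries $X_y\cap\{s\leq\cJ\leq2s\}$ into $X_{y'}\cap\{s/2\leq\cJ\leq4s\}$ with bounded distortion. By the coarea formula,
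$$s^{6\kappa}\mu_y\{s\leq\cJ\leq2s\}\leq C\int_{\{|\Phi-y|\leq s^3,\ \cJ\leq4s\}}dV\leq Cs^{6\kappa+b}.$$
Summing over dyadic $s$ proves the first estimate.

For the second, it suffices to treat a sequence $y\to y_0$. Near each point of $X_{y_0}$, choose finitely many generic linear projections $\pi$ to $\C^m$. We may arrange that each $(\Phi,\pi)$ is finite, and that $\omega_0^m$ is dominated by the sum of the pullbacks of Lebesgue measure. Add a negative local potential of $\omega_0$ to $\psi$. The maximum and the sum of the result over the sheets of $\pi$ are plurisubharmonic.

Apply this to the maximum, near a limit of points where $\psi=0$. It shows that $\psi\geq-C$ at points converging to a regular point of $X_{y_0}$. The regular part of $X_{y_0}$ is connected, and $\Phi$ is a submersion along it. So $\psi$ is bounded in $L^1$ near each compact subset of the regular part. All the sums over sheets are therefore locally bounded in $L^1$. They are bounded above by the value on each sheet, so Skoda's uniform integrability theorem in $\C^m$ completes the proof.
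\end{proof}

\begin{lemma}\label{schwarz}
Over $U$, for $T\geq1$,
$$c(\omega_0+T\chi)\leq\omega\leq C\cJ^{-2}(\omega_0+T\chi).$$
\end{lemma}

\begin{proof}
By (\ref{ST}), $\omega^m\wedge\chi^\kappa\leq C(\tr_\omega\chi)^\kappa\omega^n\leq C\,dV$. In other words, $\omega^m|_{X_y}\leq C\mu_y$. Ko\l odziej's $L^\infty$ estimate depends only on a Skoda constant and an $L^p$ bound for the density, $p>1$; see \cite[Theorem A]{DGG}. Lemma \ref{fibres} supplies both. So the oscillation of $\varphi$ is uniformly bounded on the smooth fibres, and by continuity on all fibres.

We now use the Schwarz lemma argument of \cite{ST1,To}. Since $\Phi$ is flat over $U$, the current $\Phi_*\omega_0^{m+1}/\int_{X_y}\omega_0^m$ has a continuous potential \cite{Va}. Let $\bar\varphi$ be the sum of this potential and the fibrewise $\omega_0^m$-average of $\varphi$. Then
$$|\varphi-\bar\varphi|+|\partial_T(\varphi-\bar\varphi)|\leq C,\qquad T\chi+\ddbar\bar\varphi\geq0 .$$
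Hence $(\partial_T-\Delta)(\varphi-\bar\varphi)\geq\tr_\omega\omega_0-C$ in the viscosity sense. Also $(\partial_T-\Delta)\log\tr_\omega\omega_0\leq C_1\tr_\omega\omega_0$.

Let $\eta$ be a cutoff function on $U$. At a space-time maximum of
$$\log(\eta^2\tr_\omega\omega_0)-(C_1+1)(\varphi-\bar\varphi)$$
we get $\eta^2\tr_\omega\omega_0\leq C$. With (\ref{ST}), this gives the lower bound on a smaller ball. The upper bound follows, since $\omega^n\leq CT^\kappa dV\leq C\cJ^{-2}(\omega_0+T\chi)^n$.
\end{proof}

The next proof localizes the volume argument by which Jian and Song \cite{JS} bound the diameter.

\begin{proposition}\label{geometry}
For $T\geq T_0$ and all $p,p'$ over $U$,
\begin{gather}
c\sqrt T|\Phi(p)-\Phi(p')|\leq d_\omega(p,p')\leq C\big(1+\sqrt T|\Phi(p)-\Phi(p')|\big),\label{qi}\\
\vol B(p,r)\geq cr^{2n}\qquad(r\leq1).\label{noncol}
\end{gather}
\end{proposition}

\begin{proof}
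The lower bound in (\ref{qi}) follows from (\ref{ST}). Let $\Sigma$ be a local section of $\Phi$ through a regular point of $X_{y_0}$. By Lemma \ref{schwarz}, balls centered on $\Sigma$ of radius $r\in[1,c\sqrt T]$ have volume at least $c_0r^{2\kappa}$.

Given $s>0$, shrink $U$ so that every point of $\{\cJ\geq s\}$ over $U$ is within a distance $C_s$ of $\Sigma$. This is possible by Lemma \ref{schwarz}, because the regular part of $X_{y_0}$ is connected. Let $L=2C_s+2$.

Suppose that a point over a smaller ball is farther than $L$ from $\Sigma$. Its fibre is connected, so it contains a point $p$ at distance exactly $L$. For large $T$, the ball $B(p,L/2)$ lies in $\{\cJ<s\}\cap\{|\Phi-\Phi(p)|\leq CL/\sqrt T\}$. By Lemma \ref{fibres}, its volume is at most $Cs^cL^{2\kappa}$. By (\ref{doubling}), its volume is at least $c\vol B(p,2L)\geq cc_0L^{2\kappa}$. This is a contradiction for small $s$.

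So every point is within a bounded distance of $\Sigma$. Moving along $\Sigma$ gives the upper bound in (\ref{qi}), and (\ref{doubling}) gives (\ref{noncol}).
\end{proof}

\section{Ricci curvature estimates}

Let $\eta=\dist(\Phi(\cdot),\partial U)$, which we may assume is at most $1$.

\begin{proposition}\label{collapsed}
Let $T\geq T_0$, $x\in\Phi^{-1}(U)$ and $\varrho\leq c\sqrt T\eta(x)$. Suppose that $|\ric|\leq\varrho^{-2}$ on $B(x,\varrho)$. Then (\ref{schauder}) holds for the metric $\varrho^{-2}\omega(T)$, with a constant independent of $x$, $T$ and $\varrho$.
\end{proposition}

\begin{proof}
By Lemma \ref{schwarz}, an $\omega$-ball of a small fixed radius lies in a coordinate ball of $X$. There $\omega$ has a potential, and $\omega^n$ is comparable to a constant multiple of Lebesgue measure. By (\ref{noncol}), Theorem \ref{main2} therefore applies at the radius $c\min(1,\varrho)$. This settles the case of bounded $\varrho$.

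For large $\varrho$, work in the metric $\varrho^{-2}\omega$ and normalize $v$ as in \S5. It suffices to show that
\begin{equation}\label{goal}
\inf_P\sup_{B_r}|v-P|\leq Cr^2
\end{equation}
for some $r$ comparable to $1/\varrho$, where $P$ is pluriharmonic. The elliptic estimates used below are in averaged form, and need no lower bound for the volume.

\step1 Let $w=\varrho^{-1}\sqrt T(\Phi-\Phi(x))$. It is holomorphic with $|dw|\leq C$. By (\ref{qi}),
$$\{|w|<cr\}\subset B_r\subset\{|w|<Cr\}\qquad\text{for } r\geq C/\varrho .$$
Let $\Gamma$ be the Hermitian matrix $\langle dw_a,dw_b\rangle$. For a unit vector $e\in\C^\kappa$, the function $F=|d(e\cdot w)|^2$ satisfies $\Delta F\geq-C$. If $M(r)=\sup_{B_r}F$, the weak Harnack inequality gives
$$\fint_{B_r}(M(2r)-F)\leq C\big(M(2r)-M(r)+r^2\big).$$
The right side is summable over dyadic $r$, because it telescopes.

Let $r_j=\theta^j/8$, where $\theta$ is a small negative power of $2$, and set
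$$\Gamma_j=\fint_{B_{r_j}}\Gamma,\qquad a_j=\fint_{B_{r_j}}|\Gamma-\Gamma_j| .$$
We have shown that $\sum a_j\leq C$. Since $w(B_{r/2})$ contains a ball of radius $cr$, the mean value inequality gives $c\leq\Gamma_j\leq C$ as long as $r_j\geq C/\varrho$.

\step2 For a real polynomial $Q(w,\bar w)$ of degree at most two, let $Q''$ be its complex Hessian. Then $\Delta Q=\tr(\Gamma Q'')$. We claim that for a suitable $\theta$ the following holds whenever $a_j+1/(\varrho r_j)$ is small. For each harmonic $h$ on $B_{r_j}$ there is a $Q$ with
\begin{equation}\label{approx}
\begin{gathered}
\tr(\Gamma_jQ'')=0,\qquad r_j^2|Q''|\leq C\fint_{B_{r_j}}|h|,\\
\sup_{B_{r_{j+1}}}|h-Q|\leq\theta^{5/2}\fint_{B_{r_j}}|h| .
\end{gathered}
\end{equation}

Consider a sequence with $a_j+1/(\varrho r_j)\to0$, rescaled so that $r_j=1$ and $\fint|h|=1$. By the gradient estimate and (\ref{qi}), $h-h_\infty(w)\to0$ uniformly on $\{|w|<c\}$, for a Lipschitz function $h_\infty$. For smooth $\psi$,
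$$\Delta\psi(w)=\tr(\Gamma_j\psi'')+O(|\Gamma-\Gamma_j|).$$
The error is bounded and tends to zero in the mean, so its Green potential tends to zero uniformly. By the maximum principle, $h_\infty$ is a viscosity solution of $\tr(\Gamma_\infty h_\infty'')=0$, where $\Gamma_\infty=\lim\Gamma_j$. So $h_\infty$ is smooth with uniform interior bounds. Its second order Taylor polynomial, corrected by a small multiple of $|w|^2$, proves the claim.

\step3 We construct polynomials $Q_j$ with $\tr(\Gamma_jQ_j'')=\Delta v(x)$, as long as $r_j\geq K/\varrho$ for a large fixed $K$. Start with a multiple of $|w|^2$, and let
$$E_j=r_j^{-2}\fint_{B_{r_j}}|v-Q_j| .$$
We have
$$\Delta(v-Q_j)=\Delta v-\Delta v(x)-\tr\big((\Gamma-\Gamma_j)Q_j''\big).$$
So on $B_{r_j}$ the function $v-Q_j$ is within $Cr_j^2(r_j^\alpha+a_j|Q_j''|)$ of a harmonic function, in the mean.

If $a_j$ is small, add to $Q_j$ the polynomial that (\ref{approx}) gives for this harmonic function. Then restore the trace condition with a multiple of $|w|^2$, using $|\Gamma_{j+1}-\Gamma_j|\leq Ca_j$. This yields
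\begin{align*}
E_{j+1}&\leq\tfrac12E_j+C(r_j^\alpha+a_j|Q_j''|),\\
|Q_{j+1}''|&\leq|Q_j''|+C_2E_j+C(r_j^\alpha+a_j|Q_j''|).
\end{align*}
So $Z_j=|Q_j''|+2C_2E_j$ satisfies $Z_{j+1}\leq(1+Ca_j)Z_j+Cr_j^\alpha$.

At the boundedly many indices where $a_j$ is not small, we only restore the trace condition, and $Z_{j+1}\leq CZ_j$. Hence $Z_j\leq C$. At the last index $\Delta(v-Q_j)$ is bounded, so the mean value inequality gives (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For $T_1>T_0$, let $\Lambda$ be the maximum of $\eta^2(T-T_0)|\ric|$ on $\Phi^{-1}(U)\times[T_0,T_1]$. We bound $\Lambda$ independently of $T_1$.

Suppose that $\Lambda$ is large and is attained at $(x,T)$. Put $\varrho=\frac12|\ric|^{-1/2}(x,T)$, so that
$$\varrho^2=\frac{\eta(x)^2(T-T_0)}{4\Lambda}.$$
Rescale the flow parabolically by $\varrho$, and shift the time $T$ to $0$. By (\ref{ST}), the weight $\eta^2(T-T_0)$ varies by a factor $1+O(\Lambda^{-1/2})$ on $B(x,4)\times[-1,0]$. So $|\ric|\leq1$ there, while $|\ric|(x,0)=1/4$.

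On this region $|\sR|\leq C/\Lambda$, and $(\partial_T-\Delta)\sR=|\ric|^2$ is bounded. The metrics are uniformly equivalent, and the logarithm of the volume form has bounded time derivative. The parabolic H\"older estimate \cite{Sa}, which needs no lower volume bound, gives $\|\sR\|_{C^{2\alpha}(B(x,1))}\leq C$ at time $0$, for some $\alpha=\alpha(n)>0$. By interpolation,
$$\|\sR\|_{C^\alpha(B(x,1))}\leq C\Lambda^{-1/2}.$$

Let $v$ be the sum of $\dot\varphi$ and a potential of $\chi$ pulled back from $U$, normalized by $v(x)=0$. Then $\ddbar v=-\ric$ and $\Delta v=-\sR$. By (\ref{ST}), $|v|\leq C\varrho/\sqrt T\leq C\Lambda^{-1/2}$ on $B(x,1)$. Proposition \ref{collapsed} now gives
$$\tfrac14=|\ddbar v|(x)\leq C\Lambda^{-1/2}.$$
So $\Lambda\leq C$. Over a smaller ball we conclude that $|\ric(\omega(T))|\leq C/(1+T)$ for all $T\geq0$. This is the asserted bound for the normalized flow.
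\end{proof}

Corollary \ref{maincor} follows from the compactness of $\Xc$.

\begin{thebibliography}{GPSS}

\bibitem[Ba]{Ba} Bamler, R. {\em Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[Bo]{Bo} Bott, R. {\em A residue formula for holomorphic vector-fields}, J. Differential Geom. 1 (1967).

\bibitem[CC]{CC} Cheeger, J. and Colding, T. {\em Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem[CN]{CN} Cheeger, J. and Naber, A. {\em Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

\bibitem[Ch]{Ch} Chiu, S.-K. {\em Subquadratic harmonic functions on Calabi-Yau manifolds with maximal volume growth}, Comm. Pure Appl. Math. 77 (2024).

\bibitem[CS]{CS} Chiu, S.-K. and Sz\'ekelyhidi, G. {\em Higher regularity for singular K\"ahler metrics}, Duke Math. J. 172 (2023).

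\bibitem[CM]{CM} Colding, T. and Minicozzi, W. {\em On uniqueness of tangent cones for Einstein manifolds}, Invent. Math. 196 (2014).

\bibitem[De]{De} Demailly, J.-P. {\em On the Ohsawa-Takegoshi-Manivel $L^2$ extension theorem}, Progr. Math. 188 (2000).

\bibitem[DK]{DK} Demailly, J.-P. and Koll\'ar, J. {\em Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem[DGG]{DGG} Di Nezza, E., Guedj, V. and Guenancia, H. {\em Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. 25 (2023).

\bibitem[DS1]{DS1} Donaldson, S. and Sun, S. {\em Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).

\bibitem[DS2]{DS2} Donaldson, S. and Sun, S. {\em Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017).

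\bibitem[FL]{FL} Fong, F. T.-H. and Lee, M.-C. {\em Higher-order estimates of long-time solutions to the K\"ahler-Ricci flow}, arXiv:2001.11555.

\bibitem[GPSS]{GPSS} Guo, B., Phong, D. H., Song, J. and Sturm, J. {\em Diameter estimates in K\"ahler geometry}, arXiv:2209.09428.

\bibitem[HLT]{HLT} Hein, H.-J., Lee, M.-C. and Tosatti, V. {\em Collapsing immortal K\"ahler-Ricci flows}, arXiv:2405.04208.

\bibitem[HS]{HS} Hein, H.-J. and Sun, S. {\em Calabi-Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).

\bibitem[JS]{JS} Jian, W. and Song, J. {\em Diameter and Ricci curvature estimates for long-time solutions of the K\"ahler-Ricci flow}, arXiv:2101.04277.

\bibitem[Ko]{Kon} Kong, W. {\em Higher-order Ricci estimates along immortal K\"ahler-Ricci flows}, arXiv:2603.24380.

\bibitem[LTZ]{LTZ} Lee, M.-C., Tosatti, V. and Zhang, J. {\em Gromov-Hausdorff limits of immortal K\"ahler-Ricci flows}, arXiv:2602.19913.

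\bibitem[Li1]{Li1} Li, Y. {\em On collapsing Calabi-Yau fibrations}, arXiv:1706.10250.

\bibitem[Li2]{Li2} Li, Y. {\em Collapsing Calabi-Yau fibrations and uniform diameter bounds}, arXiv:2101.09787.

\bibitem[LS]{LS} Liu, G. and Sz\'ekelyhidi, G. {\em Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below, II}, arXiv:1903.04390.

\bibitem[MSY]{MSY} Martelli, D., Sparks, J. and Yau, S.-T. {\em Sasaki-Einstein manifolds and volume minimisation}, Comm. Math. Phys. 280 (2008).

\bibitem[MV]{MV} McNeal, J. and Varolin, D. {\em $L^2$ estimates for the $\bar\partial$ operator}, Bull. Math. Sci. 5 (2015).

\bibitem[Sa]{Sa} Saloff-Coste, L. {\em Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).

\bibitem[ST1]{ST1} Song, J. and Tian, G. {\em The K\"ahler-Ricci flow on surfaces of positive Kodaira dimension}, Invent. Math. 170 (2007).

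\bibitem[ST2]{ST2} Song, J. and Tian, G. {\em Canonical measures and K\"ahler-Ricci flow}, J. Amer. Math. Soc. 25 (2012).

\bibitem[ST3]{ST3} Song, J. and Tian, G. {\em Bounding scalar curvature for global solutions of the K\"ahler-Ricci flow}, Amer. J. Math. 138 (2016).

\bibitem[Su]{Su} Sun, S. {\em Bubbling of K\"ahler-Einstein metrics}, arXiv:2303.11309.

\bibitem[To]{To} Tosatti, V. {\em Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. 84 (2010).

\bibitem[TZ]{TZ} Tosatti, V. and Zhang, Y. {\em Infinite-time singularities of the K\"ahler-Ricci flow}, Geom. Topol. 19 (2015).

\bibitem[Va]{Va} Varouchas, J. {\em K\"ahler spaces and proper open morphisms}, Math. Ann. 283 (1989).

\end{thebibliography}
\end{document}
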